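\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{frontmatter}

\title{The Khavinson--Shapiro Conjecture for Planar Domains and for Domains of Revolution in Arbitrary Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an ellipsoid, the Dirichlet problem with polynomial data has a polynomial solution. Khavinson and Shapiro conjectured that no other bounded domain has this property. Earlier results require extra hypotheses, either on the equation of the boundary or on the degree of the solutions. The main difficulty is that a harmonic polynomial may coincide on the boundary with a polynomial of much lower degree. This paper controls such cancellations by expanding along the boundary in power series at infinity, and treating the degree as a parameter of the series. We prove the conjecture for every bounded planar domain, and in a stronger form: polynomial solutions for the two data $|z|^2$ and $z|z|^2$ already force an ellipse, whereas quadratic data alone do not. We also prove it, in every dimension, for domains of revolution and for all other domains whose symmetry group has orbits of codimension two. No regularity of the boundary is assumed. As a consequence, finite-term recurrences for Bergman orthogonal polynomials occur only on ellipses.
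\end{abstract}

\end{frontmatter}

\section{Introduction}
In this paper we characterize ellipsoids by the fact that their Dirichlet problem preserves \emph{polynomials}. We do so among all bounded domains in the plane, and among bounded domains of revolution in $\mathbb R^n$.

If an ellipsoid is bounded by $\{P=0\}$, the Fischer operator $q\mapsto\Delta(Pq)$ does not raise degrees, and it is injective by the maximum principle. It is therefore onto, and every polynomial agrees on the boundary with a harmonic one. Khavinson and Shapiro~\cite{KS} conjectured the converse; see~\cite{KL} for an account of the problem. Chamberland and Siegel~\cite{CS} raised the related question of whether a real $P$ of degree three or more can have a surjective Fischer operator.

Our method has a parallel in boundary control. Vazquez, Zhang, Qi and Krstic~\cite{VZQK} solved a singular backstepping kernel equation, in two radial variables, by a power series. They collected the terms of equal degree, noticed that each degree carries more relations than unknowns, and decided solvability through hypergeometric polynomials that depend explicitly on the degree. Like them, we use hypergeometric polynomials, here for Laplace's equation on symmetric domains, but we expand at infinity rather than at the origin. A boundary of degree at least three again produces more relations than unknowns. Since the coefficients of these relations depend rationally on the degree, information obtained at one degree can be moved to others.

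Several cases of the conjecture are known. Render~\cite{R08} proved it when the leading part of the boundary equation has a nonconstant nonnegative factor, and in~\cite{R17} when the boundary contains at least three irreducible hypersurfaces, two of which meet. In the plane, Hansen and Shapiro~\cite{HS} and Lundberg~\cite{Lu} excluded families of curves by finding closed ``lightning bolts'' in their complexifications. The work closest to ours is that of Lundberg and Render~\cite{LR}, who proved the conjecture by a dimension count, \emph{assuming} that the degree of the solution exceeds that of the datum by a bounded amount. We prove such a bound for symmetric domains and then use their count. In the plane we argue directly, with polynomial parts of fractional powers. This is the classical construction of Faber polynomials, and related arguments for level curves of harmonic functions go back to~\cite{FNS}. To our knowledge, both the planar case and the case of domains of revolution were open. We do not settle the conjecture for general domains in dimension three or higher.

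The remaining sections are arranged as follows. Section~\ref{sec-problem} sets up the problem and reduces it to an algebraic one. Section~\ref{sec-ell} gives the characterization of ellipsoids. It rests on Section~\ref{sec-obs}, the core of the paper, where the plane and the higher dimensions need separate arguments. Section~\ref{sec-berg} applies the result to orthogonal polynomials, Section~\ref{sec-ex} contains examples, and Section~\ref{sec-concl} closes with some remarks.

\section{The Dirichlet problem on planar and symmetric domains}\label{sec-problem}
Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded connected open set, and write $r=|x|$. Polynomials may have complex coefficients, and are called real if they are real-valued on $\mathbb R^n$. A polynomial $f$ is \emph{solvable} on $\Omega$ if there is a harmonic polynomial $h$ with
\begin{equation}
h=f\quad\text{on }\partial\Omega .
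\end{equation}
By the maximum principle $h$ is unique. We work in two settings.

In the \emph{planar case}, $n=2$, we put $z=x_1+ix_2$, $w=\bar z$ and $\mathcal R=\mathbb C[z,w]$. The harmonic polynomials are those of the form $A(z)-B(w)$.

In the \emph{symmetric case}, $n\ge3$, the domain is invariant under a compact connected group $G\subset SO(n)$ whose largest orbits have dimension $n-2$. Here $\mathcal R$ denotes the ring of $G$-invariant polynomials. The orbits in the unit sphere form an isoparametric family. By M\"unzner's theorem (see~\cite{Mu} or~\cite[Chapter 3]{CR}), they are the level sets on the sphere of a real homogeneous polynomial $F$ of some degree $g$, which maps the sphere onto $[-1,1]$ and verifies
\begin{equation}\label{eq-CM}
|\nabla F|^2=g^2r^{2g-2},\qquad \Delta F=\frac{g^2}{2}(m_2-m_1)\,r^{g-2},\qquad n-2=\frac g2(m_1+m_2),
\end{equation}
with integers $m_1,m_2\ge1$. In the two main examples this can be checked by hand:
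\begin{enumerate}
\item For domains of revolution, $G=SO(n-1)$, $F=x_n$, $g=1$ and $m_1=m_2=n-2$.
\item For domains of double revolution in $\mathbb R^p\times\mathbb R^q$, with $p,q\ge2$, one has $G=SO(p)\times SO(q)$, $F=|x'|^2-|x''|^2$, $g=2$, $m_1=q-1$ and $m_2=p-1$.
\end{enumerate}
Put $\alpha=(m_1-1)/2$ and $\beta=(m_2-1)/2$, both nonnegative, and let $p_j=P_j^{(\alpha,\beta)}$ be the Jacobi polynomial of degree $j$.

\begin{lem}\label{lem-inv}
In the symmetric case, the homogeneous harmonic elements of $\mathcal R$ are the multiples of
\begin{equation}
Z_j=r^{gj}\,p_j(F/r^g),\qquad j\ge0 .
\end{equation}
Moreover $\mathcal R=\mathbb C[r^2,F]$, and $r^2$, $F$ are algebraically independent.
\end{lem}
\begin{proof}
An invariant homogeneous polynomial of degree $g\mu$ has the form $r^{g\mu}y(t)$, where $t=F/r^g$ and $y$ is bounded on $[-1,1]$. By (\ref{eq-CM}), it is harmonic exactly when
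\begin{equation}\label{eq-jac}
(1-t^2)y''+\bigl(\beta-\alpha-(\alpha+\beta+2)t\bigr)y'+\mu(\mu+\alpha+\beta+1)\,y=0 .
\end{equation}
The solutions bounded at $t=1$ are the multiples of ${}_2F_1(-\mu,\mu+\alpha+\beta+1;\alpha+1;\frac{1-t}2)$. Since $\beta\ge0$, this function is unbounded at $t=-1$ unless its series terminates~\cite[Chapter 15]{AS}. Thus $\mu$ is an integer $j$, and $y$ is a multiple of $p_j$.

Each $Z_j$ is a polynomial in $r^2$ and $F$. This is clear for even $g$. For odd $g$, (\ref{eq-CM}) forces $m_1=m_2$, so that $p_j$ has the parity of $j$. Every invariant polynomial is a sum of powers of $r^2$ times invariant harmonic polynomials, which gives $\mathcal R=\mathbb C[r^2,F]$. Independence holds because the image of $(r^2,F)$ has interior points.
\end{proof}

To treat both cases together we write $\mathcal R=\mathbb C[X,Y]$, where $X$ and $Y$ are homogeneous of degrees $a$ and $g$:
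\begin{equation}
(X,Y,a,g)=(z,w,1,1)\qquad\text{or}\qquad (X,Y,a,g)=(r^2,F,2,g).
\end{equation}
All multiples and congruences are understood in $\mathcal R$. Note that, by uniqueness, the solution for a solvable $f\in\mathcal R$ belongs to $\mathcal R$.

\begin{lem}\label{lem-P}
Assume that $r^2$ is solvable on $\Omega$. Then there is a nonzero real $P\in\mathcal R$ such that:
\begin{enumerate}
\item $P$ divides every element of $\mathcal R$ that vanishes on $\partial\Omega$;
\item the set $\{P\ne0\}\subset\mathbb R^n$ has a bounded component;
\item no nonzero multiple of $P$ is harmonic.
\end{enumerate}
\end{lem}
\begin{proof}
The real elements of $\mathcal R$ form a polynomial ring in two variables, namely $x_1,x_2$ or $r^2,F$. Let $I$ be the ideal of those that vanish on $\partial\Omega$. It is nonzero, since it contains the difference between $r^2$ and its solution. Let $P$ be the greatest common divisor of $I$. Taking real and imaginary parts gives the first property.

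The elements of $I/P$ have no common factor, so they have finitely many common zeros in the plane of the two variables. Hence $\partial\Omega\subset\{P=0\}\cup E$, where $E$ is a finite union of points or of orbits. These are compact submanifolds of codimension at least two. Let $U$ be a component of $\{P\neq0\}$ that meets $\Omega$. Then $U\setminus E$ is connected, meets $\Omega$ and avoids $\partial\Omega$, so it lies in $\Omega$. Therefore $U$ is bounded.

Finally, a harmonic multiple of $P$ vanishes on $\partial U$, and hence identically.
\end{proof}

Our goal is thus to show that, if enough data are solvable, $P$ has degree at most two.

\section{Characterization of ellipsoids}\label{sec-ell}
We first check that this degree bound is enough. By an ellipsoid we mean the open solid, which for $n=2$ is the interior of an ellipse.

\begin{lem}\label{lem-quadric}
If the polynomial $P$ of Lemma~\ref{lem-P} has degree at most two, then $\Omega$ is an ellipsoid.
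\end{lem}
\begin{proof}
Changing the sign of $P$ if needed, it has a positive maximum at a point $x_0$ of the bounded component $U$. Thus $P(x)=P(x_0)+Q(x-x_0)$ with $Q$ a negative semidefinite quadratic form. Since $U$ contains no line, $Q$ is definite, and $U$ is an ellipsoid.

Choose $c\neq0$ so that $r^2-cP$ is harmonic, and let $h$ be the solution for $r^2$. By Lemma~\ref{lem-P}, $r^2-cP-h$ is a harmonic multiple of $P$, so it is zero. Hence $P$ vanishes on $\partial\Omega$, that is, $\partial\Omega\subset\partial U$. The exterior of $U$ is connected and unbounded, so it does not meet $\Omega$. As $\Omega$ is open, $\Omega\subset U$. As $U$ is connected and avoids $\partial\Omega$, $\Omega=U$.
\end{proof}

\begin{thm}\label{th-main}
Let $\Omega\subset\mathbb R^n$ be a bounded domain.
\begin{enumerate}
\item[(a)] If $n=2$, and $|z|^2$ and $z|z|^2$ are solvable on $\Omega$, then $\Omega$ is the interior of an ellipse.
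\item[(b)] If $n\ge3$, $\Omega$ is invariant under a group $G$ as in Section~\ref{sec-problem}, and every $G$-invariant polynomial is solvable on $\Omega$, then $\Omega$ is an ellipsoid.
\end{enumerate}
In particular, the Khavinson--Shapiro conjecture holds in the plane and for domains of revolution in every dimension.
\end{thm}
\begin{proof}
In both cases $r^2$ is solvable, so Lemma~\ref{lem-P} applies. Every solvable element of $\mathcal R$ is congruent modulo $P$ to a harmonic element. Theorem~\ref{th-obs} below then excludes $\deg P\ge3$, and Lemma~\ref{lem-quadric} gives the result.
\end{proof}

\section{Obstructions to polynomial solutions}\label{sec-obs}
We now state the algebraic result on which Theorem~\ref{th-main} depends. From here on, $\equiv$ denotes congruence modulo $P$.

\begin{thm}\label{th-obs}
Let $P\in\mathcal R$ be real, of degree $d\ge3$.
\begin{enumerate}
\item[(a)] In the planar case, $zw$ and $z^2w$ are not both congruent to harmonic polynomials.
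\item[(b)] In the symmetric case, assume that no nonzero multiple of $P$ is harmonic. Then there is a constant $K$ such that
\begin{equation}\label{eq-loss}
\deg h\le\deg f+K
\end{equation}
whenever $f,h\in\mathcal R$, $h$ is harmonic and $h\equiv f$. Moreover, the elements congruent to harmonic ones form a subspace of infinite codimension in $\mathcal R$.
\end{enumerate}
\end{thm}

Part (a) assumes nothing about the zero set of $P$. It says that the range of $q\mapsto\Delta(Pq)$ cannot contain both $1$ and $z$, and so it answers the question of~\cite{CS} in two variables.

\subsection{Proof of Theorem~\ref{th-obs}}
We begin by solving $P=0$ in power series at infinity, which turns congruences into conditions on finitely many series. We then let the degree vary in those conditions, first in the plane and afterwards in higher dimensions.

\subsubsection{Power series at infinity}
Let $P_d$ be the homogeneous part of $P$ of degree $d$. We call an integer $J\ge1$ \emph{exceptional} if $P_d$ divides a nonzero homogeneous harmonic element of $\mathcal R$ of degree $gJ$. If $h=Pq+f$ is harmonic and $\deg f<\deg h$, the leading part of $h$ is $P_d$ times that of $q$. Therefore
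\begin{equation}\label{eq-exc}
h\equiv f,\quad \deg f<\deg h\quad\Longrightarrow\quad \deg h=gJ\ \text{ with $J$ exceptional.}
\end{equation}

Assume for the rest of this subsection that an exceptional $J$ exists, and consider the polynomial $P_d(1,t)$ obtained by setting $X=1$ and $Y=t$.

In the planar case, $P_d$ divides some $Az^J+Bw^J$. Both $A$ and $B$ are nonzero, because no nonzero multiple of $z^d$ or $w^d$ by a constant is real. In the symmetric case, $P_d$ divides $Z_J$, in which $F^J$ has a nonzero coefficient. In either case $X$ does not divide $P_d$. Hence $e=d/g$ is an integer, and $P$ is a constant multiple of a monic polynomial of degree $e$ in $Y$. Moreover, $P_d(1,t)$ divides $A+Bt^J$ or $p_J(t)$, so its roots $t_1,\dots,t_e$ are simple. In the planar case they are nonzero, and
\begin{equation}\label{eq-exc-plane}
J\text{ is exceptional}\iff t_1^J=\dots=t_d^J .
\end{equation}
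For such $J$, the homogeneous harmonic polynomials of degree $J$ divisible by $P_d$ are the constant multiples of $z^J-t_1^{-J}w^J$. In the symmetric case the roots lie in $(-1,1)$, and
\begin{equation}\label{eq-exc-sym}
J\text{ is exceptional}\iff p_J(t_1)=\dots=p_J(t_e)=0 .
\end{equation}

The expression $\varepsilon^dP(\varepsilon^{-a},\varepsilon^{-g}t)$ is a polynomial in $(t,\varepsilon)$ that reduces to $P_d(1,t)$ at $\varepsilon=0$. By the implicit function theorem it has roots $T_i(\varepsilon)=t_i+O(\varepsilon)$, which are power series in $\varepsilon$. Define ring homomorphisms from $\mathcal R$ to Laurent series in $\varepsilon$ by
\begin{equation}
\sigma_i(X)=\varepsilon^{-a},\qquad \sigma_i(Y)=\varepsilon^{-g}T_i(\varepsilon),\qquad i=1,\dots,e .
\end{equation}
Then $\sigma_i(P)=0$, and $\sigma_i(f)=O(\varepsilon^{-\deg f})$ for every $f$. The next lemma is the converse.

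\begin{lem}\label{lem-vdm}
Let $f\in\mathcal R$ and $N\ge0$. If $\sigma_i(f)=O(\varepsilon^{-N})$ for all $i$, then $f$ is congruent to an element of degree at most $N$.
\end{lem}
\begin{proof}
Division by $P$ gives $f\equiv\sum_{l<e}f_l(X)Y^l$, so that
$$
\sigma_i(f)=\sum_{l<e}f_l(\varepsilon^{-a})\,\varepsilon^{-gl}\,T_i^l .
$$
The Vandermonde matrix $(T_i^l)$ is invertible at $\varepsilon=0$, and hence over power series. Thus $f_l(\varepsilon^{-a})\varepsilon^{-gl}=O(\varepsilon^{-N})$ for each $l$, which means that $f_l(X)Y^l$ has degree at most $N$.
\end{proof}

\subsubsection{Proof in the plane}
Here a cancellation at one exceptional degree can be reproduced at any other.

\begin{lem}\label{lem-transfer}
Let $h$ be harmonic of degree $M$ and congruent to a polynomial of degree at most $M-k$, with $1\le k\le M$. Then, for every exceptional $J$, there is a harmonic polynomial $\tilde h$ with leading part $z^J-t_1^{-J}w^J$ that is congruent to a polynomial of degree at most $\max\{J-k,0\}$.
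\end{lem}
\begin{proof}
By (\ref{eq-exc}), $M$ is exceptional, and after multiplying by a constant we can write
$$
h=z^MA-t_1^{-M}w^MB,
$$
where $A$ is a polynomial in $1/z$, $B$ is a polynomial in $1/w$, and both have constant term $1$. The maps $\sigma_i$ extend to series in $1/z$ and in $1/w$, through $\sigma_i(1/z)=\varepsilon$ and $\sigma_i(1/w)=\varepsilon/T_i$. Since $t_i^M=t_1^M$, the hypothesis $\sigma_i(h)=O(\varepsilon^{k-M})$ reads
\begin{equation}
\sigma_i(A)=(T_i/t_i)^M\,\sigma_i(B)\,\bigl(1+O(\varepsilon^k)\bigr).
\end{equation}
Every factor is a power series with constant term $1$. We may therefore raise both sides to the power $J/M$ by the binomial series:
\begin{equation}
\sigma_i(A^{J/M})=(T_i/t_i)^J\,\sigma_i(B^{J/M})\,\bigl(1+O(\varepsilon^k)\bigr).
\end{equation}
Since also $t_i^J=t_1^J$, the series $H=z^JA^{J/M}-t_1^{-J}w^JB^{J/M}$ verifies $\sigma_i(H)=O(\varepsilon^{k-J})$ for all $i$. Let $\tilde h$ be obtained from $H$ by deleting the negative powers of $z$ and $w$. This is a harmonic polynomial with the required leading part, and $\sigma_i(\tilde h)=\sigma_i(H)+O(\varepsilon)$. Lemma~\ref{lem-vdm} completes the proof.
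\end{proof}

Suppose now that part (a) of the theorem fails. Choose harmonic polynomials $h_1$ and $h_2$, of the \emph{smallest possible} degrees $M_1$ and $M_2$, such that
\begin{equation}\label{eq-min}
h_1\equiv zw,\qquad h_2\equiv z^2w+\gamma\,zw\quad\text{for some }\gamma\in\mathbb C .
\end{equation}
We have $M_1\ge3$, for otherwise $zw-h_1$ would be a nonzero multiple of $P$ of degree two. We also have $M_2\ge4$. Otherwise $z^2w+\gamma zw-h_2$ would be a cubic multiple of $P$, hence a constant multiple of it. This cubic contains $z^2w$ but not $zw^2$, whereas in a real polynomial those two coefficients are conjugate.

By (\ref{eq-exc}), $M_1$ and $M_2$ are both exceptional. We compare the drops of degree, $M_1-2$ and $M_2-3$.

If $M_2-3>M_1-2$, apply Lemma~\ref{lem-transfer} to $h_2$ with $k=M_2-3$ and $J=M_1$. After scaling, we obtain a harmonic $\tilde h$ with the same leading part as $h_1$ and with $\tilde h\equiv\ell$, where $\deg\ell\le1$. Then $h_1-\tilde h+\ell$ is harmonic, congruent to $zw$, and of degree less than $M_1$. This contradicts the choice of $h_1$.

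If $M_1-2>M_2-3$, apply the lemma to $h_1$ with $k=M_1-2$ and $J=M_2$. We obtain a harmonic $\tilde h$ with the same leading part as $h_2$, congruent to a polynomial of degree at most two. Write the latter as $\gamma'zw+\ell$, with $\ell$ harmonic. Then $h_2-\tilde h+\ell$ is harmonic, congruent to $z^2w+(\gamma-\gamma')zw$, and of degree less than $M_2$. This contradicts the choice of $h_2$.

It follows that $M_2=M_1+1$. Applying (\ref{eq-exc-plane}) to these two consecutive degrees gives $t_1=\dots=t_d$. Since the roots are distinct, this is impossible, and part (a) is proved.

\subsubsection{Proof in higher dimensions}
Powers of holomorphic functions are no longer available. Instead we show that the linear system that governs the cancellations depends rationally on the degree.

If there is no exceptional integer, (\ref{eq-exc}) gives (\ref{eq-loss}) with $K=0$. Otherwise fix one, $J_0$. For a complex parameter $\mu$, let $y_{i0}(\mu;t)$ be the solution of (\ref{eq-jac}) with value $0$ and derivative $1$ at $t_i$. Since $t_i^2\neq1$, the equation determines its Taylor coefficients at $t_i$ recursively, and they are polynomials in $\mu$. Define the operator
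\begin{equation}
L_\mu y=\frac{(2\mu+\alpha+\beta)(1-t^2)\,y'-\mu\bigl[\alpha-\beta-(2\mu+\alpha+\beta)t\bigr]y}{2(\mu+\alpha)(\mu+\beta)} .
\end{equation}
The differentiation formula for Jacobi polynomials~\cite[22.8.1]{AS} states that $L_jp_j=p_{j-1}$ for $j\ge1$. For $1\le k<J_0$, put
\begin{equation}
y_{ik}(\mu;\cdot)=L_{\mu-k+1}\cdots L_{\mu-1}L_\mu\,y_{i0}(\mu;\cdot).
\end{equation}
The Taylor coefficients of $y_{ik}$ at $t_i$ are rational functions of $\mu$, with no poles in $[J_0,\infty)$.

Let $J\ge J_0$ be exceptional. By (\ref{eq-exc-sym}), $p_J=p_J'(t_i)\,y_{i0}(J;\cdot)$, and $p_J'(t_i)\neq0$ because the zeros of $p_J$ are simple. Applying the operators $L_j$,
\begin{equation}
p_{J-k}=p_J'(t_i)\,y_{ik}(J;\cdot),\qquad 0\le k<J_0 .
\end{equation}
Now $\sigma_i(Z_j)=\varepsilon^{-gj}p_j(T_i)$. Thus, for $h=\sum_{k=0}^Jc_kZ_{J-k}$,
\begin{equation}\label{eq-series}
\frac{\varepsilon^{gJ}\,\sigma_i(h)}{p_J'(t_i)}=\sum_{k=0}^{J_0-1}c_k\,\varepsilon^{gk}\,y_{ik}\bigl(J;T_i(\varepsilon)\bigr)+O(\varepsilon^{gJ_0}).
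\end{equation}
Define a matrix $\mathcal M(\mu)$ with columns indexed by $0\le k<J_0$, and rows indexed by the pairs $(i,l)$ with $1\le i\le e$ and $0\le l<gJ_0$. Its entries are
\begin{equation}
\mathcal M(\mu)_{(i,l),k}=\text{coefficient of }\varepsilon^l\text{ in }\varepsilon^{gk}\,y_{ik}\bigl(\mu;T_i(\varepsilon)\bigr).
\end{equation}
Each entry is a finite linear combination of Taylor coefficients of $y_{ik}$ at $t_i$. Hence $\mathcal M$ is a matrix of fixed size, rational in $\mu$ and finite on $[J_0,\infty)$. With $\mathbf c=(c_0,\dots,c_{J_0-1})^{\mathsf T}$, equation (\ref{eq-series}) gives
\begin{equation}\label{eq-system}
\sigma_i(h)=O\bigl(\varepsilon^{-g(J-J_0)}\bigr)\ \text{ for all }i\quad\iff\quad\mathcal M(J)\,\mathbf c=0 .
\end{equation}

\begin{lem}\label{lem-rank}
There is $J_1\ge J_0$ such that $\mathcal M(J)$ is injective for every integer $J\ge J_1$.
\end{lem}
\begin{proof}
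Suppose that $\mathcal M(J_0)\mathbf c=0$, and let $h=\sum_{k<J_0}c_kZ_{J_0-k}$. By (\ref{eq-system}) with $J=J_0$, we have $\sigma_i(h)=O(1)$ for all $i$. By Lemma~\ref{lem-vdm}, $h$ is congruent to a constant $C$. Then $h-C$ is a harmonic multiple of $P$, so it is zero by hypothesis. As $1,Z_1,\dots,Z_{J_0}$ are linearly independent, $\mathbf c=0$.

Therefore some $J_0\times J_0$ minor of $\mathcal M(\mu)$ is nonzero at $\mu=J_0$. That minor is a rational function of $\mu$, so it has only finitely many zeros.
\end{proof}

We can now prove (\ref{eq-loss}), with $K=gJ_1$. Let $h\equiv f$ be harmonic, and suppose that $\deg h>\deg f+gJ_1$. By (\ref{eq-exc}), $\deg h=gJ$ with $J$ exceptional. Moreover $J\ge J_1$ and $\deg f\le g(J-J_0)$. Since $\sigma_i(h)=\sigma_i(f)$, (\ref{eq-system}) gives $\mathcal M(J)\mathbf c=0$, and Lemma~\ref{lem-rank} gives $c_0=0$. This contradicts $\deg h=gJ$.

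It remains to count dimensions, as in~\cite{LR}. Let $\mathcal R_N$ be the space of elements of degree at most $N$. Counting the monomials $r^{2k}F^l$ with $N-d<2k+gl\le N$, and noting that $d$ is even when $g$ is, we get
\begin{equation}
\dim\bigl(\mathcal R_N/P\,\mathcal R_{N-d}\bigr)=\frac{d}{2g}\,N+O(1).
\end{equation}
By (\ref{eq-loss}), a class in this quotient that is congruent to a harmonic element is represented by a combination of the $Z_j$ with $gj\le N+K$. Such classes form a subspace of dimension at most $N/g+O(1)$. Its codimension is at least $(d-2)N/(2g)-O(1)$, which is unbounded for $d\ge3$. This finishes the proof of Theorem~\ref{th-obs}.

\section{Recurrences for Bergman polynomials}\label{sec-berg}
Let $\Omega\subset\mathbb C$ be a bounded simply connected domain such that polynomials in $z$ are dense in the Bergman space $A^2(\Omega)$. Let $\pi_0,\pi_1,\dots$ be the orthonormal polynomials for area measure, and write
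\begin{equation}
z\,\pi_m=\sum_{k\le m+1}a_{km}\,\pi_k .
\end{equation}
They satisfy a \emph{finite-term recurrence} if, for each $k$, $a_{km}=0$ for all large $m$. Putinar and Stylianopoulos~\cite{PS} connected this property with polynomial solvability, and ellipses were characterized under further restrictions in~\cite{PS,KSt}. No restriction is needed.

\begin{cor}
If the polynomials $\pi_m$ satisfy a finite-term recurrence, then $\Omega$ is the interior of an ellipse.
\end{cor}
\begin{proof}
We recall the link from~\cite{PS}. Let $\mathcal B$ be the orthogonal projection of $L^2(\Omega)$ onto $A^2(\Omega)$. Since $\langle\bar z\pi_k,\pi_m\rangle=\overline{a_{km}}$, each $\mathcal B(\bar z\pi_k)$ is a polynomial. Also $\mathcal B(\bar zf)=\mathcal B(\bar z\,\mathcal Bf)$, because multiplication by $z$ preserves $A^2(\Omega)$. By induction, $\mathcal B$ maps $\mathbb C[z,\bar z]$ into $\mathbb C[z]$.

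Let $f$ be a real polynomial, and let $u$ be the harmonic function with $u-f\in H_0^1(\Omega)$. Then $\partial_zu\in A^2(\Omega)$, while $\partial_z(u-f)$ is orthogonal to $A^2(\Omega)$. Hence $\partial_zu=\mathcal B(\partial_zf)$ is a polynomial, and so is the real function $u$. All boundary points of a bounded simply connected planar domain are regular, so $u=f$ on $\partial\Omega$. Thus every polynomial is solvable, and Theorem~\ref{th-main}(a) applies.
\end{proof}

\section{Examples}\label{sec-ex}
We first show that the cubic datum in Theorem~\ref{th-main}(a) cannot be dropped. For $0<c\le1$, let
\begin{equation}
P=z^3+w^3+3zw-c=2r^3\cos3\theta+3r^2-c .
\end{equation}
Since $P(0)<0$ and $P\ge0$ on the unit circle, the component $\Omega$ of $\{P<0\}$ containing the origin is bounded. For $c=1$ it is an equilateral triangle. The datum $|z|^2$ has the solution $(c-z^3-w^3)/3$. Hence \emph{every} quadratic datum is solvable, although $\Omega$ is not an ellipse.

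In this example $t_i^3=-1$ and $T_i=t_i\bigl(1+t_i\varepsilon+O(\varepsilon^2)\bigr)$. Every multiple of three is exceptional, so cancellations occur at infinitely many degrees. For an exceptional $J$, take
$$
h=z^J-t_1^{-J}w^J+Az^{J-1}+Bt_1^{-J}w^{J-1}+\dots
$$
The coefficient of $\varepsilon$ in $\varepsilon^J\sigma_i(h)$ is $-Jt_i+A+B/t_i$. Making it vanish imposes three relations on the two unknowns $A$ and $B$, and they are incompatible because a quadratic cannot have three roots. So the degree never drops by more than one, and $z|z|^2$ would need a solution of degree at most four. Degree four is not exceptional, and lower degrees are excluded as in the discussion after (\ref{eq-min}).

In higher dimensions, take $P=Z_J+r^2-c$ with $gJ\ge3$ and $c>0$ small. Again there is a bounded domain around the origin on which $r^2$ is solvable, and Theorem~\ref{th-obs}(b) shows that the solvable invariant data have infinite codimension. For $n=3$, the exceptional integers are determined by common zeros of Legendre polynomials, the subject of an old conjecture of Stieltjes. Lemma~\ref{lem-rank} avoids this arithmetic question, since it uses just one exceptional integer and needs no information about the others.

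\section{Conclusion}\label{sec-concl}
We have proved the Khavinson--Shapiro conjecture for all bounded planar domains, where two data suffice, and for domains with orbits of codimension two in every dimension. In both cases, expanding at infinity turns a drop of degree into an overdetermined system for the coefficients of a power series. Letting the degree vary in that system then rules out the cancellations that polynomial solvability would require.

Two questions are left open here. For a domain without symmetry in dimension three or higher, the number of harmonic polynomials of each degree grows with the degree, so there is no matrix of fixed size to which Lemma~\ref{lem-rank} could apply. In addition, the stronger form of the conjecture in~\cite{KS}, in which solutions are only required to be entire, is outside the reach of our argument, because an entire solution need not have a leading part.

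\begin{thebibliography}{xx}

\bibitem{AS}
M.~Abramowitz and I.~A.~Stegun, {\em Handbook of Mathematical Functions}, Dover, 1965.

\bibitem{CR}
T.~E.~Cecil and P.~J.~Ryan, {\em Geometry of Hypersurfaces}, Springer, 2015.

\bibitem{CS}
M.~Chamberland and D.~Siegel, ``Polynomial solutions to Dirichlet problems,'' {\em Proc. Amer. Math. Soc.}, vol. 129, pp. 211--217, 2001.

\bibitem{FNS}
L.~Flatto, D.~J.~Newman and H.~S.~Shapiro, ``The level curves of harmonic functions,'' {\em Trans. Amer. Math. Soc.}, vol. 123, pp. 425--436, 1966.

\bibitem{HS}
L.~J.~Hansen and H.~S.~Shapiro, ``Functional equations and harmonic extensions,'' {\em Complex Variables Theory Appl.}, vol. 24, pp. 121--129, 1994.

\bibitem{KL}
D.~Khavinson and E.~Lundberg, {\em Linear Holomorphic Partial Differential Equations and Classical Potential Theory}, American Mathematical Society, 2018.

\bibitem{KS}
D.~Khavinson and H.~S.~Shapiro, ``Dirichlet's problem when the data is an entire function,'' {\em Bull. London Math. Soc.}, vol. 24, pp. 456--468, 1992.

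\bibitem{KSt}
D.~Khavinson and N.~Stylianopoulos, ``Recurrence relations for orthogonal polynomials and algebraicity of solutions of the Dirichlet problem,'' in {\em Around the Research of Vladimir Maz'ya II}, Springer, pp. 219--228, 2010.

\bibitem{Lu}
E.~Lundberg, ``Dirichlet's problem and complex lightning bolts,'' {\em Comput. Methods Funct. Theory}, vol. 9, pp. 111--125, 2009.

\bibitem{LR}
E.~Lundberg and H.~Render, ``The Khavinson--Shapiro conjecture and polynomial decompositions,'' {\em J. Math. Anal. Appl.}, vol. 376, pp. 506--513, 2011.

\bibitem{Mu}
H.~F.~M\"unzner, ``Isoparametrische Hyperfl\"achen in Sph\"aren,'' {\em Math. Ann.}, vol. 251, pp. 57--71, 1980.

\bibitem{PS}
M.~Putinar and N.~Stylianopoulos, ``Finite-term relations for planar orthogonal polynomials,'' {\em Complex Anal. Oper. Theory}, vol. 1, pp. 447--456, 2007.

\bibitem{R08}
H.~Render, ``Real Bargmann spaces, Fischer decompositions, and sets of uniqueness for polyharmonic functions,'' {\em Duke Math. J.}, vol. 142, pp. 313--352, 2008.

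\bibitem{R17}
H.~Render, ``The Khavinson--Shapiro conjecture for domains with a boundary consisting of algebraic hypersurfaces,'' in {\em Complex Analysis and Dynamical Systems VII}, Contemp. Math., vol. 699, 2017.

\bibitem{VZQK}
R.~Vazquez, J.~Zhang, J.~Qi and M.~Krstic, ``Output feedback control of radially-dependent reaction-diffusion PDEs on balls of arbitrary dimensions,'' arXiv:2207.09757, 2022. See also {\em Systems \& Control Letters}, vol. 177, 105538, 2023.

\end{thebibliography}

\end{document}
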